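\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mc}{\mathcal}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\slim}{s-lim}

\title[Finitely many bound states]{Finitely Many Bound States for the Schr\"odinger Equation with Arbitrary Time Dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Schr\"odinger equation in $\R^d$, $d\ge3$, with a real potential such that $|V(t,x)|\le M\jb x^{-\sigma}$, $\sigma>2$. The potential may be large and merely measurable in time, and no spectral condition is imposed. We prove that the non-scattering solutions form a space of finite dimension, bounded in terms of $d$, $\sigma$ and $M$. The condition $\sigma>2$ is sharp. All solutions obey a global Strichartz-type estimate once finitely many modes are removed.\\
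For $d\ge5$ we bound the dimension by a power of the critical $L^\infty_tL^{d/2}_x$ norm. This allows several centers, moving and rescaling arbitrarily.\\
As an application, we obtain localization of the bound states for stationary and quasi-periodic potentials.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $d\ge 3$ and $H_0=-\Delta$. We study the equation
\begin{equation}\label{eq}
i\partial_tu=(H_0+V(t,x))u,\qquad u(0)=f\in L^2(\R^d),
\end{equation}
where $V$ is real and measurable. Our main hypothesis is
\begin{equation}\label{hyp}
|V(t,x)|\le M\jb x^{-\sigma}\quad\text{for some }\sigma>2 .
\end{equation}
Let $U(t,s)$ be the unitary propagator and $U_0(t)=e^{-itH_0}$. By Cook's method the wave operator $\Omega=\slim_{t\to\infty}U(0,t)U_0(t)$ exists and is an isometry. Its range consists of the data that scatter. The orthogonal complement
\[
\mc B=(\Ran\Omega)^\perp=\{f:\ U_0(-t)U(t,0)f\rightharpoonup0\text{ as }t\to\infty\}
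\]
is the space of \emph{bound states}, also called weakly bound or weakly localized states.

If $V$ does not depend on time, $\mc B$ is spanned by finitely many eigenfunctions. Beceanu and Soffer \cite{BS} studied a fixed profile in $\R^3$ moving along a rough path. They proved Strichartz estimates after removing finitely many modes. For this they assumed half a derivative on the path, small oscillation at large times, and the absence of threshold obstructions for the profile.

For general time dependence there is no conserved energy and no spectral theory. In three dimensions a bound state can even leave every bounded set (Remark \ref{spread}). It is therefore conceivable that a cleverly driven well could hold infinitely many states, spread over larger and larger scales. We show that this cannot happen. Finiteness of the number of bound states, and dispersion modulo finitely many modes, follow from \eqref{hyp} alone.

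The new ingredient is a use of mass conservation. Let $v(s)=U_0(-s)u(s)-f$. Then $\|v\|^2=-2\re\jb{f,v}$. So the quadratic quantity $\int\|v(s)\|^2s^{-2}ds$ is determined by pairing $f$ with the linear expression
\[
\int s^{-1}U_0(-s)V(s)u(s)\,ds .
\]
Differentiation in the spectral variable of $H_0$ cancels the factor $s^{-1}$. What remains is the difference of the outgoing and incoming radiation, plus a term that is negligible at large scales. This yields an estimate on all scales at once, in terms of the radiation and finitely many moments of $u$ (Proposition \ref{modes}). The exponent in $s^{-2}$ can be moved a little in either direction. One direction counts the bound states and the other gives dispersion.

\subsection{Main results}

\begin{theorem}[Finitely many bound states]\label{thm1}
Let $d\ge3$. There is $N=N(d,\sigma,M)$ such that $\dim\mc B\le N$ for every real $V$ satisfying \eqref{hyp}.

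Consequently there are orthonormal solutions $u_1,\dots,u_n$, with $n\le N$, such that every solution of \eqref{eq} satisfies
\[
\lim_{t\to\infty}\Big\|u(t)-U_0(t)\Omega^*f-\sum_{j=1}^n\jb{u_j(0),f}\,u_j(t)\Big\|_{L^2}=0 .
\]
\end{theorem}

The theorem fails for $\sigma=2$, since $H_0-c\jb x^{-2}$ has infinitely many eigenvalues when $c>(d-2)^2/4$.

Let $p=2d/(d-2)$ be the endpoint Strichartz exponent.

\begin{theorem}[Dispersion modulo finitely many modes]\label{thm2}
Let $d\ge3$. There are $e_1,\dots,e_N\in L^2$, depending only on $d,\sigma,M$, with the following property. For every real $V$ satisfying \eqref{hyp} and every $q\in(p,\infty)$ there are functions $\psi_1(t,x),\dots,\psi_N(t,x)$ such that all solutions of \eqref{eq} satisfy
\begin{equation}\label{stri}
\Big\|u(t)-\sum_{j=1}^N\jb{e_j,u(\lfloor t\rfloor)}\,\psi_j(t)\Big\|_{L^2_t(\R;\,L^p_x+L^q_x)}\le C\|f\|_{L^2}.
\end{equation}
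Moreover $\|\psi_j\|_{L^2([n,n+1];L^p+L^q)}\le C$ for all $n\in\mathbb Z$. Here $C=C(d,\sigma,M,q)$.
\end{theorem}

Taking $q$ close to $p$ gives the corresponding local decay estimate in $L^2_{t,x}$, with any weight $\jb x^{-1-\epsilon}$. The sum in \eqref{stri} cannot be replaced by the projection on $\mc B$, because a well may hold a state for a long time and then be switched off. We do not know whether $q=p$ is allowed.

In higher dimensions we need no localization of $V$ at all.

\begin{theorem}[A scale-invariant bound]\label{thm3}
Let $d\ge5$. Let $V$ be real and bounded on $[0,t]\times\R^d$ for each $t$, with $V\in L^\infty_tL^{d/2}_x$. Then $\Omega$ exists and
\[
\dim\mc B\le C_d\big(1+\|V\|_{L^\infty_tL^{d/2}_x}\big)^{2d}.
\]
\end{theorem}

This is a time-dependent counterpart of the Cwikel--Lieb--Rozenblum inequality (see \cite{RS4}), in which the power is $d/2$. We do not claim that our power is optimal.

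\subsection{Potentials in rough motion}
Consider
\[
V(t,x)=\sum_{k=1}^{k_0}\lambda_k(t)^2\,V_k\big(t,\lambda_k(t)(x-\gamma_k(t))\big),
\]
where each $V_k$ satisfies \eqref{hyp}, and $\gamma_k$ and $\lambda_k>0$ are measurable.

Suppose that $\log\lambda_k$ and $\gamma_k(t)-tv_0$ are bounded, for a common velocity $v_0$. Then Theorems \ref{thm1} and \ref{thm2} apply after a Galilean transformation. No regularity of the motion is needed, and the profiles may have zero-energy resonances or eigenvalues.

If $d\ge5$, Theorem \ref{thm3} applies to all paths $\gamma_k$ and all locally bounded $\lambda_k$, with a bound independent of them. For $d=3,4$, general unbounded motion is not covered by our results.

\subsection{History of the problem}
For time-periodic potentials, completeness goes back to Yajima \cite{Ya} and Howland \cite{Ho}. Bound states were characterized geometrically by Yajima--Kitada \cite{YK} and Enss--Veseli\'c \cite{EV}. Korotyaev \cite{Ko} proved that a rapidly decreasing periodic potential has finitely many Floquet eigenfunctions. Goldberg \cite{Go} obtained Strichartz estimates for periodic potentials in a critical class, under assumptions on the bound states.

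Without periodicity, small potentials were treated by Rodnianski--Schlag \cite{RoS}, Markovian ones by Pillet \cite{Pi}, and moving profiles in \cite{RSS,BS}.

For large potentials with general time dependence, and for nonlinear equations, solutions split into a free wave and a weakly bound part. This is due to Tao \cite{T04,T07}, Liu--Soffer \cite{LS} and Soffer--Wu \cite{SW1}. Describing the weakly bound part is a central open problem of that theory; see the review \cite{So}.

For $d\ge5$ the weakly bound part has compactness properties. These come from the double Duhamel argument \cite{T07} or from incoming and outgoing projections. The latter were used by Soffer--Wu \cite{SW2} to prove local decay for quasi-periodic potentials with $\sigma>6$, for $d\ge8$ and conditionally for $d\ge5$. For localized potentials in $d\ge5$, finiteness of $\dim\mc B$ is within reach of those arguments, and our proof of Theorem \ref{thm3} is an averaged trace version of the double Duhamel argument.

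For $d\le4$ the time integrals in those arguments diverge. What was known there is that the weakly bound part spreads no faster than $t^{1/2+}$ and, in some settings, that its energy is localized; see \cite{T04} and Soffer--Stewart \cite{SS}. We know of no earlier bound on $\dim\mc B$ in $\R^3$ for large potentials with general time dependence, even for smooth and compactly supported ones.

\subsection{An application}
Finite dimensionality excludes spreading when the driving is stationary. Let $S_t$ be a measurable, measure-preserving flow on a probability space $\Sigma$. Let $V_\zeta(t,x)=\mathsf V(S_t\zeta,x)$, where $\mathsf V$ is real and measurable and $|\mathsf V(\zeta,x)|\le M\jb x^{-\sigma}$, $\sigma>2$. This includes stationary random potentials, and quasi-periodic potentials with arbitrary frequencies, for which $\zeta$ is the phase.

\begin{corollary}\label{erg}
Let $d\ge3$. For almost every $\zeta$, each solution for the potential $V_\zeta$ is the sum of a scattering solution and a solution $u_b$ such that
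\[
\lim_{r\to\infty}\limsup_{t\to\infty}\frac1t\int_0^t\int_{|x|>r}|u_b(s,x)|^2\,dx\,ds=0 .
\]
\end{corollary}

\begin{remark}\label{spread}
Without stationarity this fails in $\R^3$. The following adiabatic construction is in the spirit of the self-similar examples of Soffer--Wu discussed in \cite{SS}.

Take $0\le W\in C_c^\infty$, $W\neq0$, and let $c_0$ be its critical coupling. For $c>c_0$ let $\phi_c>0$ be the normalized ground state of $H_0-cW$, with energy $-k^2$. Then
\[
8\pi k=c^2\iint e^{-k|x-y|}(W\phi_c)(x)\,(W\phi_c)(y)\,dx\,dy .
\]
As $c\downarrow c_0$ we have $k\to0$, so $\int W\phi_c\to0$. Since $\phi_c$ is bounded in $H^2\subset L^\infty$, it follows that $\|\nabla\phi_c\|_{L^2}^2\le c\int W\phi_c^2\to0$.

Apply the adiabatic theorem \cite{Ka} on the coupling intervals $[c_0+2^{-n-1},c_0+2^{-n}]$, with errors at most $2^{-n}$. This gives $c(t)\downarrow c_0$ and a normalized solution for $V=-c(t)W$ whose distance to $\C\phi_{c(t)}$ tends to zero. Its Fourier transform concentrates at the origin. Hence it is a bound state whose mass in every ball tends to zero.
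\end{remark}

\section{Notations and basic estimates}

\subsection{Notations}
We write $\|\cdot\|$ for $L^2$ norms. Inner products are linear in the second variable, and the Fourier transform is unitary. Implicit constants may depend on $d,\sigma,M$, except in the proof of Theorem \ref{thm3}.

We use three standard facts about the free flow. The first is the dispersive estimate $\|U_0(t)\|_{L^{q'}\to L^q}\le|t|^{-d(1/2-1/q)}$ for $2\le q\le\infty$. The other two are the endpoint Strichartz estimate \cite{KT} and local smoothing \cite{KY}:
\[
\|U_0(t)f\|_{L^2_tL^p_x}+\|\jb x^{-1}|\nabla|^{1/2}U_0(t)f\|_{L^2_{t,x}}\les\|f\| .
\]

Let $\nu=(d-2)/4$ and $\mathfrak h=L^2(S^{d-1})$, with norm $|\cdot|$. The map
\[
g\mapsto\tilde g,\qquad\tilde g(\mu)(\omega)=2^{-1/2}\mu^\nu\hat g(\sqrt\mu\,\omega),
\]
is unitary from $L^2(\R^d)$ onto $L^2((0,\infty);\mathfrak h)$ and turns $H_0$ into multiplication by $\mu$. Set $D=\partial_\mu-\nu/\mu=\mu^\nu\partial_\mu\mu^{-\nu}$. Then
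\begin{equation}\label{Dx}
D\tilde g=-\frac i{2\sqrt\mu}\sum_{j=1}^d\omega_j\,\widetilde{x_jg}.
\end{equation}

The letters $T$ and $r$ range over $\{1,2,4,\dots\}$. Fix $0\le\varphi\in C_c^\infty((\frac12,2))$ with $\sum_{j\in\mathbb Z}\varphi(2^j\mu)^2=1$ for $\mu>0$. Put $\varphi_T(\mu)=\varphi(T\mu)$ for $T\ge2$. Let $\varphi_1$ equal $\varphi$ on $(0,1]$ and $1$ on $[1,\infty)$. Thus $\sum_T\varphi_T^2=1$. Define
\[
g_T(\tau)=(2\pi)^{-1/2}\int_0^\infty e^{-i\mu\tau}\varphi_T(\mu)\tilde g(\mu)\,d\mu,\qquad\tau\in\R .
\]
This is a dyadic form of the translation representation of Lax and Phillips \cite{LP}. The variable $\tau$ is the time at which the free wave passes the origin.

Define $(Dg)_T$ by the same formula with $D\tilde g$ in place of $\tilde g$, in the sense of distributions. Define $g_T^\circ$ with $T^{-1}(\varphi_T'+\nu\varphi_T/\mu)$ in place of $\varphi_T$. Then
\begin{gather}
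\sum_T\|g_T\|^2=\|g\|^2,\qquad\sum_T\|g_T^\circ\|^2\les\|g\|^2,\label{planch}\\
(U_0(s)g)_T(\tau)=g_T(\tau+s),\qquad(U_0(s)g)^\circ_T(\tau)=g^\circ_T(\tau+s),\label{transl}\\
i\tau g_T=(Dg)_T+Tg_T^\circ.\label{leib}
\end{gather}
Throughout, $R=T+|\tau|$, and
\[
\|g\|_{(b)}^2=\sum_T\int_\R R^{2b}|g_T(\tau)|^2\,d\tau .
\]
The quantity $\|Dg\|_{(b)}$ is defined likewise. Note that $|\jb{f,g}|\le\|f\|_{(-b)}\|g\|_{(b)}$. For functions on spacetime we use
\[
\|w\|_{[\lambda]}^2=\iint\frac{|w(s,x)|^2}{\jb s\,(\jb x^2+|s|)^{1+\lambda}}\,dx\,ds .
\]
Finally, we fix
\[
\kappa=\frac{\min(1,\sigma-2)}{20},\qquad a=\frac{1+\beta}2,\qquad|\beta|\le\frac\kappa2 .
\]
Up to and including Proposition \ref{modes}, all constants are uniform in $\beta$.

\subsection{Basic estimates}
The first lemma locates a spatially localized function in the variables $(T,\tau)$.

\begin{lemma}\label{loc}
Let $g$ be supported in $|x|\le2r$. Put $L=T+r\sqrt T$ and $m=\min(1,r/\sqrt T)$. Then
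\begin{equation}\label{loc1}
\begin{aligned}
\|(1+|\tau|/L)^2g_T\|&\les m^{3/2}\|g\|,\\
\|(1+|\tau|/L)^2(Dg)_T\|&\les r\sqrt T\,m^{3/2}\|g\| .
\end{aligned}
\end{equation}
Moreover, for $0\le b\le5/8$ and $f\in L^2$,
\begin{equation}\label{loc2}
\begin{aligned}
\|U_0(s)g\|_{(b)}&\les\log(2r)\,(r^2+|s|)^b\|g\|,\\
\|\one_{|x|\le2r}U_0(s)f\|&\les\log(2r)\,(r^2+|s|)^b\|f\|_{(-b)} .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The $L^2$ norm of $\tilde g$ on the support of $\varphi_T$ is $\les m^{d/2}\|g\|\le m^{3/2}\|g\|$. If $m=1$ this is Plancherel's theorem. Otherwise it follows from $\|\hat g\|_\infty\les r^{d/2}\|g\|$. The same bound applies to each $x^\alpha g$.

On that support $\mu\ge1/(2T)$ and $|\partial_\mu^n\varphi_T|\les T^n$. By \eqref{Dx}, an application of $D$ costs a factor $r\sqrt T$, and each application of $\partial_\mu=D+\nu/\mu$ costs at most $L$. Plancherel's theorem in $\mu$ gives \eqref{loc1}.

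By \eqref{transl} and \eqref{loc1},
\[
\|U_0(s)g\|_{(b)}^2\les\sum_T(L+|s|)^{2b}m^3\|g\|^2 .
\]
There are $O(\log 2r)$ terms with $T\le r^2$, and for these $L\le2r^2$. For $T>r^2$ we have $L\le2T$ and $m^3=(r^2/T)^{3/2}$. Since $2b<3/2$, these terms sum to $O((r^2+|s|)^{2b})$. This proves the first bound in \eqref{loc2}, and the second follows by duality.
\end{proof}

Next is a Hardy inequality.

\begin{lemma}\label{hardy}
For $\rho\in L^2$ one has $\|\rho\|_{(a)}\les\|D\rho\|_{(a-1)}+\|\rho\|$.
\end{lemma}

\begin{proof}
By \eqref{leib},
\[
R^a|\rho_T|\le R^{a-1}|(D\rho)_T|+T^a(|\rho_T|+|\rho_T^\circ|).
\]
So it suffices to bound the $\ell^2$ norm of $T^a\|\tilde\rho\|_{L^2(J_T)}$, where $J_T=[\frac1{4T},\frac2T]$ and $T\ge2$. Put
\[
y=\mu^{-\nu}\tilde\rho,\qquad\varepsilon_T=\sum_{T/4\le T'\le8T}\big\|(T'+|\tau|)^{a-1}(D\rho)_{T'}\big\| .
\]
Then $\|\varepsilon\|_{\ell^2}\les\|D\rho\|_{(a-1)}$.

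Let $\psi\in C_c^\infty(J_T;\mathfrak h)$ and define $g$ by $\tilde g=\mu^{-\nu}\psi$. Then $g_{T'}=0$ unless $T/4\le T'\le8T$. For those $T'$, Plancherel's theorem and Poincar\'e's inequality give $\|(T'+|\tau|)g_{T'}\|\les T^\nu\|\psi'\|$. Hence
\[
|\jb{\psi',y}|=|\jb{\tilde g,D\tilde\rho}|\les T^{\nu-a}\varepsilon_T\|\psi'\| .
\]
The functions $\psi'$ are dense among those of mean zero on $J_T$. If $c_T$ is the mean of $y$ on $J_T$, we obtain $\|y-c_T\|_{L^2(J_T)}\les T^{\nu-a}\varepsilon_T$.

Let $\eta=\nu+\frac12-a$, which exceeds $1/5$ because $d\ge3$. Since $|J_T\cap J_{2T}|\sim1/T$, we have $|c_{2T}-c_T|\les T^\eta(\varepsilon_T+\varepsilon_{2T})$. Also $|c_2|\les\|\rho\|$. Therefore
\[
T^a\|\tilde\rho\|_{L^2(J_T)}\les\varepsilon_T+T^{-\eta}|c_T|\les T^{-\eta}\|\rho\|+\sum_{2\le T'\le T}(T'/T)^\eta\varepsilon_{T'} .
\]
Young's inequality concludes the proof.
\end{proof}

For a source $F(s,x)$ define $h_T(s,\tau)=(DF(s))_T(\tau-s)$ and
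\[
\mc E^2=\sum_T\int R^{2\kappa-1}\Big(\int\jb s^{\kappa-1}|h_T(s,\tau)|\,ds\Big)^2d\tau,\qquad\mc W=\|\jb x^\sigma F\|_{[2\kappa]} .
\]
The following estimate is the main use of $\sigma>2$.

\begin{lemma}\label{error}
$\mc E\les\mc W$.
\end{lemma}

\begin{proof}
Write $F=\sum_rF_r$ with $F_r=\one_{r\le\jb x<2r}F$. We estimate the contribution of one pair $(r,T)$ to $\mc E$, and then sum by the triangle inequality.

Let $G(s)=\jb s^{-1-\kappa}\|F_r(s)\|$. By Cauchy--Schwarz and the definition of $\mc W$,
\begin{equation}\label{G}
\|G\|_{L^1(|s|\le r^2)}\les r^{1+2\kappa-\sigma}\mc W,\qquad\|G\|_{L^2(|s|\ge r^2)}\les r^{-\sigma}\mc W .
\end{equation}
Put $\Lambda=1+|\tau-s|/L$. We have $\jb s\le R(1+|\tau-s|/T)\le2rR\Lambda$. Therefore
\[
R^{\kappa-1/2}\jb s^{\kappa-1}|(DF_r(s))_T(\tau-s)|\les T^{3\kappa-1/2}r^{2\kappa}k(s,\tau),
\]
where $k=\jb s^{-1-\kappa}\Lambda\,|(DF_r(s))_T(\tau-s)|$. By \eqref{loc1},
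\[
\|\Lambda k(s,\cdot)\|_{L^2_\tau}\les r\sqrt T\,m^{3/2}G(s).
\]
For $|s|\le r^2$ we use Minkowski's inequality. For $|s|\ge r^2$ we use $(\int k\,ds)^2\le2L\int\Lambda^2k^2\,ds$. Together with \eqref{G}, this gives
\[
\Big\|\int k\,ds\Big\|_{L^2_\tau}\les r\sqrt T\,m^{3/2}\,r^{-\sigma}\big(r^{1+2\kappa}+L^{1/2}\big)\mc W .
\]
Since $L^{1/2}\les r/m$, $3\kappa<1/4$ and $10\kappa<\sigma-2$, we conclude that
\[
\mc E\les\mc W\sum_{r,T}T^{3\kappa}m^{1/2}r^{2+4\kappa-\sigma}\les\mc W\sum_rr^{2+10\kappa-\sigma}\les\mc W.\qedhere
\]
\end{proof}

\section{Proof of the main statements}

We begin with an inhomogeneous problem. Let $u\in C(\R;L^2)$ satisfy
\begin{equation}\label{inh}
\begin{gathered}
i\partial_su=H_0u+F,\qquad u(0)=f,\\
\sup_s\|\jb x^\sigma F(s)\|<\infty,\qquad\|u(s)\|\le\|f\|\ \text{ for all }s\in\R .
\end{gathered}
\end{equation}
Set
\[
v(s)=U_0(-s)u(s)-f=-i\int_0^sU_0(-s')F(s')\,ds' .
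\]
For Schwartz $g$, the function $\|\jb x^{-\sigma}U_0(s)g\|$ is integrable. This follows from the dispersive estimate, since $\jb x^{-\sigma}\in L^{\max(2,d/2)}$. Hence $U_0(-s)u(s)$ has weak limits $f_\pm$ as $s\to\pm\infty$, and $\|f_\pm\|\le\|f\|$. Define
\[
\mc D^2=\int_{|s|\ge1}\frac{\|v(s)\|^2}{|s|^{1+2a}}\,ds,\qquad\mc R=\|f_+\|_{(-a)}+\|f_-\|_{(-a)} .
\]
The quantities $\mc D$, $\mc R$, $\mc W$ and $\|u\|_{[\kappa]}$ are finite. Also, for every $S$,
\begin{equation}\label{short}
\sup_{|s|\le S}\|v(s)\|\le\int_{-S}^S\|F(s)\|\,ds\le C_S\mc W .
\end{equation}

We have $\partial_sv_T(s,\tau)=-i(F(s))_T(\tau-s)$, and similarly for $v_T^\circ$. Thus \eqref{leib} becomes
\begin{equation}\label{key}
(s-\tau)\,\partial_sv_T=h_T+iT\,\partial_sv_T^\circ .
\end{equation}
Fix $T$ and sum \eqref{loc1} over the pieces $F_r$. In $L^2_{\rm loc}(d\tau)$ we find $\partial_sv_T=O(\jb s^{-2})$ and $h_T=O(\jb s^{-1})$, hence also $\partial_sv_T^\circ=O(\jb s^{-1})$. So all the $s$-integrals below converge absolutely in $L^2_{\rm loc}(d\tau)$, and
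\begin{equation}\label{ends}
\int_0^{\pm\infty}\partial_sv_T\,ds=(f_\pm-f)_T .
\end{equation}

\begin{lemma}\label{ibp}
Let $\psi_R(s)$, $R\ge1$, be a measurable family of functions that are locally Lipschitz for $s\ne0$ and constant on each of $[-1,0)$ and $(0,1]$. Suppose that
\[
|\psi_R(s)|+|s\psi_R'(s)|\les\max(|s|/R,R/|s|)^\kappa\qquad\text{for }|s|\ge1 .
\]
Then
\[
\sum_T\int R^{-2a}\Big|\int\psi_R(s)\,\partial_sv_T(s,\tau)\,ds\Big|^2d\tau\les\mc D^2+\mc W^2 .
\]
\end{lemma}

\begin{proof}
Let
\[
\delta_T(\tau)^2=\int_{|s|\ge1}\big(|v_T|^2+|v_T^\circ|^2\big)|s|^{-1-2a}ds .
\]
By \eqref{planch}, $\sum_T\|\delta_T\|^2\les\mc D^2$. Let $\chi=\chi_0(|s|/R)$, where $\chi_0$ is smooth, vanishes on $[0,2]$, and equals $1$ on $[3,\infty)$.

Integrate by parts on each half-line, using $v(0)=0$. By Cauchy--Schwarz,
\[
\Big|\int(1-\chi)\psi_R\,\partial_sv_T\,ds\Big|\les\int_{1\le|s|\le3R}\Big(\frac R{|s|}\Big)^\kappa|v_T|\,\frac{ds}{|s|}\les R^a\delta_T(\tau).
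\]
On the support of $\chi$ we have $|s-\tau|\ge|s|/2$. There we use \eqref{key} and integrate by parts in the term with $v_T^\circ$. The boundary terms vanish because $v$ is bounded in $L^2$. This gives
\[
\Big|\int\chi\psi_R\,\partial_sv_T\,ds\Big|\les\int\jb s^{\kappa-1}|h_T|\,ds+T\int_{|s|\ge2R}\Big(\frac{|s|}R\Big)^\kappa|v_T^\circ|\,\frac{ds}{s^2} .
\]
The last term is $\les TR^{a-1}\delta_T\le R^a\delta_T$. Since $R^{-a}\le R^{\kappa-1/2}$, the claim follows from Lemma \ref{error}.
\end{proof}

The next estimate is the central step.

\begin{proposition}\label{apriori}
There is $\beta_0\in(0,\kappa/2]$ such that, for $|\beta|\le\beta_0$, every solution of \eqref{inh} satisfies
\[
\mc D+\|f\|_{(-a)}+\|u\|_{[\kappa]}\les\mc R+\mc W .
\]
\end{proposition}

\begin{proof}
Lemma \ref{ibp} with $\psi_R=\one_{s>0}$, together with \eqref{ends}, gives
\begin{equation}\label{fD}
\|f\|_{(-a)}\les\mc R+\mc D+\mc W .
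\end{equation}
We now bound $\mc D$. Let $\theta(s)=\sgn(s)\min(1,|s|^{-2a})$ and
\[
\rho=2a\int_{|s|\ge1}|s|^{-1-2a}v(s)\,ds=\int\theta(s)\,\partial_sv(s)\,ds .
\]
The hypothesis $\|u(s)\|\le\|f\|$ says that $\|v(s)\|^2\le-2\re\jb{f,v(s)}$. By Lemma \ref{hardy},
\begin{equation}\label{mass}
a\mc D^2\le-\re\jb{f,\rho}\les\|f\|_{(-a)}\big(\|D\rho\|_{(a-1)}+\|\rho\|\big).
\end{equation}
By \eqref{short} and Cauchy--Schwarz, for every $S\ge1$,
\begin{equation}\label{rho0}
\|\rho\|\les C_S\mc W+S^{-a}\mc D .
\end{equation}
By \eqref{leib} and \eqref{key},
\[
(D\rho)_T=\int\theta\,\big(i\tau\,\partial_sv_T-T\partial_sv_T^\circ\big)\,ds=i\int s\theta(s)\,\partial_sv_T\,ds-i\int\theta\,h_T\,ds .
\]
The last integral contributes $O(\mc E)$ to $\|D\rho\|_{(a-1)}$, because $R^{a-1}|\theta|\les R^{\kappa-1/2}\jb s^{\kappa-1}$. In the other integral, $s\theta(s)$ is nearly constant. Precisely,
\begin{gather*}
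s\theta(s)=R^{-\beta}+\beta R^{-\beta}\psi_R(s)-(1-|s|)_+,\\
\psi_R(s)=\beta^{-1}\big((R/\max(1,|s|))^\beta-1\big),
\end{gather*}
with $\psi_R=0$ if $\beta=0$. Note that $R^{a-1}R^{-\beta}=R^{-a}$.

By \eqref{ends}, the first of these three terms contributes $\|f_+-f_-\|_{(-a)}$. The functions $\psi_R$ satisfy the hypothesis of Lemma \ref{ibp} uniformly for $|\beta|\le\kappa/2$, so the second term contributes $O(|\beta|(\mc D+\mc W))$. The third contributes $O(\mc W)$, by \eqref{short}. Thus
\begin{equation}\label{rho1}
\|D\rho\|_{(a-1)}\les\mc R+|\beta|\mc D+\mc W .
\end{equation}
Combining \eqref{fD}--\eqref{rho1}, we obtain
\[
\mc D^2\le C(\mc D+\mc R+\mc W)\big((|\beta|+S^{-1/4})\mc D+\mc R+C_S\mc W\big),
\]
with $C$ independent of $\beta$ and $S$. Choose $\beta_0$ and $S$ so that $C(\beta_0+S^{-1/4})\le1/2$. Then $\mc D\les\mc R+\mc W$, and by \eqref{fD} the same holds for $\|f\|_{(-a)}$.

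Finally, $u(s)=U_0(s)v(s)+U_0(s)f$. The first term has $[\kappa]$-norm $\les\mc D+\mc W$, by \eqref{short}. For the second, \eqref{loc2} and $\beta\le\kappa/2$ give
\[
\|U_0(s)f\|_{[\kappa]}^2\les\|f\|_{(-a)}^2\sum_r\int\frac{\log^2(2r)\,ds}{\jb s\,(r^2+|s|)^{\kappa/2}}\les\|f\|_{(-a)}^2.\qedhere
\]
\end{proof}

When $F=Vu$, the quantity $\mc W$ is of lower order than $\|u\|_{[\kappa]}$. It can then be replaced by finitely many moments of $f$.

\begin{proposition}\label{modes}
There are $e_1,\dots,e_N\in L^2$, depending only on $d,\sigma,M$, with the following property. Let $u$ satisfy \eqref{inh} with $F=Vu+F_0$, where $V$ is real and satisfies \eqref{hyp}. Then, for $|\beta|\le\beta_0$,
\[
\mc Q:=\mc D+\|f\|_{(-a)}+\mc W\les\sum_{j=1}^N|\jb{e_j,f}|+\mc R+\mc W_0,
\]
where $\mc W_0=\|\jb x^\sigma F_0\|_{[2\kappa]}$.
\end{proposition}

\begin{proof}
Let $Q_S=\{(s,x):\jb x^2+|s|\le S\}$. Then
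\[
\mc W\le M\|u\|_{[2\kappa]}+\mc W_0\le MS^{-\kappa/2}\|u\|_{[\kappa]}+M\|u\|_{L^2(Q_S)}+\mc W_0 .
\]
Fix $S=S(d,\sigma,M)$ large. By Proposition \ref{apriori} we may absorb the first term, so
\[
\mc Q\les\|u\|_{L^2(Q_S)}+\mc R+\mc W_0 .
\]
The function $u-U_0(s)f$ vanishes at $s=0$ and solves the equation with potential $V$ and source $VU_0(s)f+F_0$. By unitarity of $U$,
\[
\sup_{|s|\le S}\|v(s)\|\le\int_{-S}^S\big(\|VU_0(s)f\|+\|F_0(s)\|\big)\,ds .
\]
Define $K:L^2(\R^d)\to L^2([-S,S]\times\R^d)$ by $Kf=\jb x^{-2}U_0(s)f$. We have shown that
\begin{equation}\label{QK}
\mc Q\les\|Kf\|+\mc R+\mc W_0 .
\end{equation}

The operator $K$ does not depend on $V$, and it is compact. Indeed, its restriction to bounded frequencies is compact, and by local smoothing the norm of its restriction to $|\xi|\ge k$ tends to zero as $k\to\infty$. By \eqref{loc2}, summed over dyadic shells, we also have $\|K^*w\|_{(5/8)}\les\|w\|$.

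Given $\epsilon>0$, choose orthonormal $w_1,\dots,w_N$ such that the projection $P$ on their span satisfies $\|K^*(1-P)\|\le\epsilon$. Since $a\le9/16$, H\"older's inequality gives $\|g\|_{(a)}\le\|g\|^{1/10}\|g\|_{(5/8)}^{9/10}$. Hence $\|K^*(1-P)w\|_{(a)}\les\epsilon^{1/10}\|w\|$. With $e_j=K^*w_j$, duality yields
\[
\|Kf\|\le\sum_{j=1}^N|\jb{e_j,f}|+C\epsilon^{1/10}\|f\|_{(-a)} .
\]
For small $\epsilon$ the last term is absorbed in \eqref{QK}.
\end{proof}

We shall apply this proposition to the translates $s\mapsto u(t+s)$. Condition \eqref{hyp} is invariant under time translation, and the weak limits become $U_0(t)f_\pm$. By \eqref{transl},
\begin{equation}\label{flux}
\|U_0(t)g\|_{(-a)}^2\le\sum_T\int\frac{|g_T(\tau)|^2}{(1+|\tau-t|)^{2a}}\,d\tau .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $\beta=-\beta_0$, so that $2a<1$. Let $N$ be as in Proposition \ref{modes}, and suppose that $\mc B$ contains a subspace $\mc B_0$ of dimension $N+1$. Since $\mc B$ depends only on $V$ for $t\ge0$, we may assume that $V=0$ for $t<0$.

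We first remove almost all of the incoming radiation. Let $0<\epsilon<1/2$. Choose the projection $\Pi$ on a finite span of Hermite functions so that $(1-\Pi)|_{\mc B_0}$ has Hilbert--Schmidt norm at most $\epsilon$. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ for $t\le-1$ and to $0$ for $t\ge0$. For a unit vector $g\in\mc B_0$ put
\[
u(t)=U(t,0)g-\chi(t)U_0(t)\Pi g .
\]
Then $\|u(t)\|\le1$, with equality for $t\ge0$. Also
\[
i\partial_tu=(H_0+V)u+F_0,\qquad F_0=-i\chi'(t)U_0(t)\Pi g .
\]
The weak limits of $U_0(-t)u(t)$ are $0$ at $+\infty$ and $(1-\Pi)g$ at $-\infty$.

Since $2a<1$, \eqref{flux} shows that the average of $\|U_0(t)g'\|_{(-a)}^2$ over $t\in[t_0,2t_0]$ is $\les t_0^{-2a}\|g'\|^2$, for every $g'\in L^2$ and $t_0\ge1$. Apply this to the images under $1-\Pi$ of an orthonormal basis of $\mc B_0$, and sum. We find $t\in[t_0,2t_0]$ such that
\[
\|U_0(t)(1-\Pi)g\|_{(-a)}\les\epsilon\,t^{-a}\qquad\text{for all unit vectors }g\in\mc B_0 .
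\]
As $\dim\mc B_0>N$, we can choose such a $g$ with $\jb{e_j,u(t)}=0$ for all $j$.

Apply Proposition \ref{modes} to $s\mapsto u(t+s)$. The source $F_0$ is supported in $-t-1\le s\le-t$ and is a Schwartz function of $x$. Hence $\mc W_0\le C_\Pi t^{-1}$, and
\[
\mc D\les\epsilon\,t^{-a}+C_\Pi t^{-1}.
\]
On the other hand, for $s<-t-1$ we have
\[
\|v(s)\|\ge\|u(t)\|-\|u(t+s)\|\ge1-\epsilon .
\]
Thus $\mc D\gtrsim t^{-a}$. The implicit constants do not depend on $\epsilon$ or $t_0$. Taking first $\epsilon$ small and then $t_0$ large gives a contradiction.

So $\dim\mc B\le N$. The asymptotic formula follows because $f-\Omega\Omega^*f$ is the orthogonal projection of $f$ on $\mc B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Constants may now depend on $q$. Let $b=\frac d2(\frac12-\frac1q)$, so that $b>1/2$. Choose $\beta\in(0,\beta_0]$ and $\epsilon>0$ with $(1+\epsilon)a<b$.

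We use an incoming and outgoing decomposition of the kind introduced by Enss \cite{En}. Let $\mathbf n$ run over the $2d$ signed coordinate vectors. Write $1=\sum_{\mathbf n}P_{\mathbf n}$, where $P_{\mathbf n}$ is a Fourier multiplier whose symbol is smooth away from $0$, homogeneous of degree $0$, and supported in $\xi\cdot\mathbf n\ge c|\xi|$, $c>0$. For a solution $u$ of \eqref{eq} set
\[
z(t)=\sum_{\mathbf n}\big(\one_{x\cdot\mathbf n>0}\,P_{\mathbf n}U_0(t)f_++\one_{x\cdot\mathbf n\le0}\,P_{\mathbf n}U_0(t)f_-\big).
\]
Then $\|z\|_{L^2_tL^p_x}\les\|f\|$. Let $Y=L^2([0,1];L^p+L^q)$. We claim that, with $F=Vu$,
\begin{equation}\label{claim}
\|u-z\|_Y\les\mc Q .
\end{equation}

The difference $u-z$ is a sum of terms $\one_{x\cdot\mathbf n>0}P_{\mathbf n}(u(s)-U_0(s)f_+)$ and of analogous terms with $f_-$. We treat the former; the latter are symmetric under time reversal. We have
\[
u(s)-U_0(s)f_+=U_0(s)v(s)+U_0(s)(f-f_+).
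\]
By the Strichartz estimate, the first term contributes $\les\int_0^1\|F\|\,ds\les\mc W$. For the second, define
\[
A_Tg=\one_{x\cdot\mathbf n>0}\,U_0(s)P_{\mathbf n}\varphi_T(H_0)^2g,\qquad0\le s\le1 .
\]
It remains to bound $\sum_T\|A_T(f-f_+)\|_Y$. By the Strichartz estimate for $T=1$ and Bernstein's inequality for $T\ge2$,
\begin{equation}\label{A1}
\|A_Tg\|_Y\les T^{-b}\|g\| .
\end{equation}
Now let $g$ be supported in $|y|\le2r$, and let $s'\ge\max(2T,C_0r\sqrt T)$ with $C_0$ large. Then, for every $n$,
\begin{equation}\label{A2}
\|A_TU_0(-s')g\|_Y\les_nT^{-b}(T/s')^n\|g\| .
\end{equation}
To see this, split the kernel into dyadic pieces $|\xi|\sim k$, where $k\sim T^{-1/2}$ if $T\ge2$ and $k\gtrsim1$ if $T=1$. The phase is $(x-y)\cdot\xi+(s'-s)|\xi|^2$. For $x\cdot\mathbf n>0$ its derivative in the direction $\mathbf n$ is $\gtrsim ks'$, so its gradient has length $\gtrsim|x|+ks'$. Integration by parts bounds this piece of the kernel by $C_nk^d(k|x|+k^2s')^{-n}$. Since $\|g\|_{L^1}\les r^{d/2}\|g\|$ and $rk\les k^2s'$, the piece has $L^q$ norm $\les_nk^{2b}(k^2s')^{-n}\|g\|$. Summing in $k$ gives \eqref{A2}.

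Choose $s_T\in[2T^{1+\epsilon},4T^{1+\epsilon}]$ with $\|v(s_T)\|\les s_T^a\mc D$. With a weakly convergent integral,
\[
f-f_+=-v(s_T)+i\int_{s_T}^\infty U_0(-s')V(s')u(s')\,ds' .
\]
By \eqref{A1} and \eqref{A2},
\begin{multline*}
T^b\|A_T(f-f_+)\|_Y\les s_T^a\mc D\\
+\sum_rr^{-\sigma}\int_{s_T}^\infty\big(\one_{s'\le C_0r\sqrt T}+(T/s')^n\big)\|\one_{|x|\le2r}u(s')\|\,ds' .
\end{multline*}
By \eqref{loc2}, \eqref{short} and the definition of $\mc D$, for $S\ge1$,
\[
\int_0^S\|\one_{|x|\le2r}u(s')\|\,ds'\les S\,(r^2+S)^a\log(2r)\,\mc Q .
\]
The first part of the sum occurs only for $r\gtrsim\sqrt T$. It is therefore
\[
\les\sqrt T\,\mc Q\sum_rr^{1+2a-\sigma}\log(2r)\les\sqrt T\,\mc Q .
\]
The second part is $\les T^ns_T^{1+a-n}\mc Q\les\mc Q$, if $n$ is large. Hence
\[
\|A_T(f-f_+)\|_Y\les T^{(1+\epsilon)a-b}\mc Q .
\]
This is summable in $T$, which proves \eqref{claim}.

We finish with a factorization argument as in \cite{Do}. Let $X$ be the Hilbert space completion of $L^2$ in $\|\cdot\|_{(-a)}$. For $n\in\mathbb Z$ define the linear map
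\[
J_nf=\big((\jb{e_j,u(n)})_{j\le N},\,U_0(n)f_+,\,U_0(n)f_-\big)\in\C^N\oplus X\oplus X .
\]
Apply \eqref{claim} and Proposition \ref{modes} to $u(n+\cdot)$. This gives $\|(u-z)(n+\cdot)\|_Y\les\|J_nf\|$. So there are uniformly bounded operators $Z_n:\C^N\oplus X\oplus X\to Y$, vanishing on $(\Ran J_n)^\perp$, such that $(u-z)(n+\cdot)=Z_nJ_nf$ for all $f$.

Let $\psi_j(n+\cdot)$ be the image under $Z_n$ of the $j$-th basis vector of $\C^N$. On $[n,n+1)$,
\[
u-\sum_j\jb{e_j,u(n)}\psi_j=z+Z_n\big(0,U_0(n)f_+,U_0(n)f_-\big)(\cdot-n).
\]
Since $2a>1$, \eqref{flux} gives $\sum_n\|U_0(n)f_\pm\|_{(-a)}^2\les\|f\|^2$. This proves \eqref{stri}.
\end{proof}

The next proof is independent of the preceding ones.

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $M=2+\|V\|_{L^\infty_tL^{d/2}_x}$. Implicit constants now depend only on $d$. By H\"older's inequality and the dispersive estimate,
\begin{equation}\label{VUV}
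\|V(s)U_0(s-s')V(s')\|_{L^2\to L^2}\le M^2|s-s'|^{-2}.
\end{equation}
In the same way $\|V(t)U_0(t)g\|=O(t^{-2})$ for Schwartz $g$, so $\Omega$ exists.

Let $u_1,\dots,u_n$ be orthonormal solutions with data in $\mc B$, and let $\varrho=\sum_j|u_j|^2$. Let $\mathbf u(t):\C^n\to L^2$ be the corresponding isometry, and $\mathbf w(t)=U_0(-t)\mathbf u(t)$. Then $\mathbf w'=-iU_0(-t)V\mathbf u$ and $\mathbf w(t)\rightharpoonup0$.

Put $\Gamma=1+10M^2$ and $t_1=2\Gamma t_0$. For $t\in[t_0,2t_0]$ let
\[
A=\mathbf w(t)-\mathbf w(0),\qquad B=\mathbf w(t)-\mathbf w(t_1).
\]
Then $A^*B=1-\mathbf w(0)^*\mathbf w(t)-A^*\mathbf w(t_1)$. By \eqref{VUV},
\[
\|A^*\mathbf w(t_1)\|\le M^2\int_0^t\int_{t_1}^\infty\frac{ds'\,ds}{(s'-s)^2}\le\frac1{10}.
\]
Thus, for large $t_0$,
\begin{equation}\label{trace}
\re\Tr A^*B\ge\tfrac45n\qquad\text{for all }t\in[t_0,2t_0].
\end{equation}

For $\delta>0$ split $V=V^\flat+V^\sharp$, where $V^\flat(s,x)=V(s,x)\one_{|s-t||V(s,x)|\le\delta}$. Splitting the Duhamel integrals accordingly gives $A=A^\flat+A^\sharp$ and $B=B^\flat+B^\sharp$. The dual endpoint Strichartz estimate and H\"older's inequality give
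\[
\|A^\flat\|_{HS}^2+\|B^\flat\|_{HS}^2\les M\,I^\flat(t),\qquad I^\flat(t)=\int_0^{t_1}\!\!\int|V^\flat|\varrho\,dx\,ds .
\]
The kernel of $U_0(s)$ has constant modulus $(4\pi|s|)^{-d/2}$. Hence
\[
|\Tr A^{\sharp*}B^\sharp|\le\sqrt n\,\|A^{\sharp*}B^\sharp\|_{HS}\le\sqrt n\int_0^t\!\int_t^{t_1}\frac{\|V^\sharp(s)\|\,\|V^\sharp(s')\|}{(s'-s)^{d/2}}\,ds'\,ds .
\]
We use $(s'-s)^{d/2}\ge(s'-s)\big((t-s)(s'-t)\big)^{(d-2)/4}$ and Hilbert's inequality. This gives
\[
|\Tr A^{\sharp*}B^\sharp|\les\sqrt n\,I^\sharp(t),\qquad I^\sharp(t)=\int_0^{t_1}\!\!\int|s-t|^{1-d/2}|V^\sharp|^2\,dx\,ds .
\]

Now fix $(s,x)$ and average over $t\in[t_0,2t_0]$. The averages of $|V^\flat|$ and of $|s-t|^{1-d/2}|V^\sharp|^2$ are bounded, respectively, by constant multiples of
\[
\frac\delta{s+t_0}\qquad\text{and}\qquad\frac{\delta^{2-d/2}|V(s,x)|^{d/2}}{s+t_0}.
\]
For $s\le4t_0$ this follows by integrating over all $t\in\R$, using $d>4$. For $s>4t_0$ the bounds hold pointwise in $t$. Consequently, for some $t\in[t_0,2t_0]$,
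\[
I^\flat(t)\les\delta n\log\Gamma,\qquad I^\sharp(t)\les\delta^{2-d/2}M^{d/2}\log\Gamma .
\]
Take $\delta=c_d/(M\log\Gamma)$, with $c_d$ so small that $A^\flat$ and $B^\flat$ have Hilbert--Schmidt norms at most $\sqrt n/10$. Those of $A$ and $B$ are at most $2\sqrt n$. So $|\Tr A^*B-\Tr A^{\sharp*}B^\sharp|\le n/2$. By \eqref{trace},
\[
\sqrt n\les I^\sharp(t)\les M^{d-2}(\log\Gamma)^{d/2-1}\les M^d.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{erg}]
Let $P(\zeta)=1-\Omega_\zeta\Omega_\zeta^*$ be the projection on the bound states of $V_\zeta$. It is strongly measurable in $\zeta$. From $U_\zeta(t,0)\Omega_\zeta=\Omega_{S_t\zeta}U_0(t)$ we get
\[
U_\zeta(t,0)P(\zeta)=P(S_t\zeta)U_\zeta(t,0).
\]
Let $\phi_r(\zeta)=\|\one_{|x|>r}P(\zeta)\|_{HS}^2$. By Theorem \ref{thm1}, $\phi_r\le N$ and $\phi_r\downarrow0$ as $r\to\infty$. The solution $u_b(t)=U_\zeta(t,0)P(\zeta)f$ satisfies
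\[
\|\one_{|x|>r}u_b(t)\|^2\le\phi_r(S_t\zeta)\|f\|^2 .
\]
By Birkhoff's theorem, the time averages of $\phi_r(S_t\zeta)$ converge almost surely to the conditional expectation of $\phi_r$ on the invariant sets. This tends to zero almost surely as $r\to\infty$, by dominated convergence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} M. Beceanu, A. Soffer, \emph{The Schr\"odinger equation with a potential in rough motion}, Comm. Partial Differential Equations 37 (2012).

\bibitem{Do} R. G. Douglas, \emph{On majorization, factorization, and range inclusion of operators on Hilbert space}, Proc. Amer. Math. Soc. 17 (1966).

\bibitem{En} V. Enss, \emph{Asymptotic completeness for quantum mechanical potential scattering. I}, Comm. Math. Phys. 61 (1978).

\bibitem{EV} V. Enss, K. Veseli\'c, \emph{Bound states and propagating states for time-dependent Hamiltonians}, Ann. Inst. H. Poincar\'e A 39 (1983), 159--191.

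\bibitem{Go} M. Goldberg, \emph{Strichartz estimates for the Schr\"odinger equation with time-periodic $L^{n/2}$ potentials}, J. Funct. Anal. 256 (2009).

\bibitem{Ho} J. Howland, \emph{Scattering theory for Hamiltonians periodic in time}, Indiana Univ. Math. J. 28 (1979).

\bibitem{Ka} T. Kato, \emph{On the adiabatic theorem of quantum mechanics}, J. Phys. Soc. Japan 5 (1950).

\bibitem{KY} T. Kato, K. Yajima, \emph{Some examples of smooth operators and the associated smoothing effect}, Rev. Math. Phys. 1 (1989).

\bibitem{KT} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).

\bibitem{Ko} E. L. Korotyaev, \emph{On the eigenfunctions of the monodromy operator of the Schr\"odinger operator with a time-periodic potential}, Math. USSR-Sb. 52 (1985), 423--438.

\bibitem{LP} P. Lax, R. Phillips, \emph{Scattering Theory}, Academic Press, 1967.

\bibitem{LS} B. Liu, A. Soffer, \emph{The large time asymptotics of nonlinear multichannel Schr\"odinger equations}, arXiv:2501.07732.

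\bibitem{Pi} C.-A. Pillet, \emph{Asymptotic completeness for a quantum particle in a Markovian short range potential}, Comm. Math. Phys. 105 (1986).

\bibitem{RS4} M. Reed, B. Simon, \emph{Methods of Modern Mathematical Physics IV}, Academic Press, 1978.

\bibitem{RoS} I. Rodnianski, W. Schlag, \emph{Time decay for solutions of Schr\"odinger equations with rough and time-dependent potentials}, Invent. Math. 155 (2004).

\bibitem{RSS} I. Rodnianski, W. Schlag, A. Soffer, \emph{Dispersive analysis of charge transfer models}, Comm. Pure Appl. Math. 58 (2005).

\bibitem{So} A. Soffer, \emph{A new paradigm for scattering theory of linear and nonlinear waves: review and open problems}, arXiv:2408.14269.

\bibitem{SS} A. Soffer, G. Stewart, \emph{Weakly localized states of one dimensional Schr\"odinger equations have localized energy}, arXiv:2510.16283.

\bibitem{SW1} A. Soffer, X. Wu, \emph{On the large time asymptotics of Schr\"odinger type equations with general data}, preprint, 2022.

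\bibitem{SW2} A. Soffer, X. Wu, \emph{Local decay estimates}, arXiv:2211.00500.

\bibitem{T04} T. Tao, \emph{On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation}, Dyn. Partial Differ. Equ. 1 (2004).

\bibitem{T07} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007).

\bibitem{Ya} K. Yajima, \emph{Scattering theory for Schr\"odinger equations with potentials periodic in time}, J. Math. Soc. Japan 29 (1977).

\bibitem{YK} K. Yajima, H. Kitada, \emph{Bound states and scattering states for time periodic Hamiltonians}, Ann. Inst. H. Poincar\'e A 39 (1983), 145--157.

\end{thebibliography}
\end{document}
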